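\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amsthm}
\usepackage{times}\usepackage{geometry}

\newtheorem{pro}{Proposition}
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cnj}[pro]{Conjecture}
\newtheorem{cor}[pro]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\s}{\Sigma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\wt}{\widetilde}

\title[Double covers with $g(\wt M)\le g(M)-n$]{Double covers with
$g(\wt M)\le g(M)-n$\\[3pt] and Shalen's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n$ we construct a closed orientable hyperbolic 3-manifold $M$
with a double cover $\wt M$ whose Heegaard genus is at most $g(M)-n$.
The loss is a definite fraction of the genus. This disproves Shalen's
Conjecture that a finite cover lowers the Heegaard genus by at most one.
\end{abstract}
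\maketitle

Let $M$ be a compact orientable 3-manifold and let $\wt M$ be a connected
$d$-fold cover of $M$. We write $g(\cdot)$ for the Heegaard genus of a
3-manifold, and also for the genus of a surface. Heegaard surfaces lift to
Heegaard surfaces, so
$$g(\wt M)-1\le d\,(g(M)-1).$$
The genus can also go down; a hyperbolic example is due to Reid \cite{reid}.
Others come from the one-sided splittings of Rubinstein \cite{rub}. Suppose
that $M$ is closed and contains a one-sided surface whose exterior is a
handlebody of genus $g$. Then the double cover dual to this surface has genus
at most $g$. Puncturing the surface shows that $g(M)\le g+1$, so a minimal
genus splitting of this kind loses at most one. Shalen \cite{shalen}
conjectured that no cover loses more:

\begin{cnj}[Shalen's Conjecture]
\label{cnj:shalen}
If $M$ is a compact orientable hyperbolic 3-manifold, then
$g(\wt M)\ge g(M)-1$ for every finite cover $\wt M$ of $M$.
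\end{cnj}

Our result is the following.

\begin{thm}
\label{thm:main}
There is $\varepsilon>0$ with the following property. For every $n$ there is a
closed orientable hyperbolic 3-manifold $M$ with a double cover $\wt M$ so that
$$g(M)\ge g(\wt M)+n \qquad\text{and}\qquad g(M)\ge(1+\varepsilon)\,g(\wt M).$$
There are also finite volume examples in which $M$ has one cusp.
\end{thm}

\begin{rmk}
The handles are saved by the mechanism that underlies Morimoto's Conjecture on
connected sums of knots \cite{mc}: gluing along a primitive annulus costs no
genus. We replace the one-sided surface by a complex in which four sheets meet
along each singular curve. Near such a curve there are two gluings that cost
nothing, but they cross. In $\wt M$ they are performed near different lifts of
the curve, and in $M$ only one of them is available. To show that $M$ has no
substitute we follow the plan used by Kobayashi and Rieck \cite{kr} against
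Morimoto's Conjecture. A large distance in the curve complex forces a Heegaard
surface to compress to a surface of a known form, and we then count handles
for each possible form.
\end{rmk}

Theorem~\ref{thm:main} has the following consequence.

\begin{cor}
\label{cor:shalen}
Conjecture~\ref{cnj:shalen} is false, and it remains false if $1$ is replaced
by any other constant. The counterexamples satisfy
$\operatorname{rank}\pi_1(M)\le g(M)-n+1$.
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:shalen}]
Only the last statement needs comment. The group $\pi_1(M)$ is generated by
$\pi_1(\wt M)$ and one more element, so its rank is at most $g(\wt M)+1$.
\end{proof}

Thus any counterexample of degree two must have rank smaller than genus. The
first manifolds with that property are due to Boileau and Zieschang \cite{bz},
and the first hyperbolic ones to Li \cite{li-rank}, who also used annulus sums
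and twisted $I$-bundles. Shalen made the analogous conjecture for the rank of
the fundamental group. That one holds trivially for double covers, and we say
nothing about it.

\section{The proof.}

Most of the work goes into a manifold $C$ with connected boundary. It has a
double cover of genus at most a certain number $g_0$, while $g(C)\ge g_0+n$. At
the end we pass from $C$ to hyperbolic manifolds using two known results. The
first is due to Li \cite{li-amal}. The second is due to Rieck and Sedgwick
\cite{rs}; see also \cite{mr}.

\begin{pro}
\label{pro:li}
Let $M_1$ and $M_2$ be compact orientable irreducible 3-manifolds, each bounded
by a connected surface of genus $h\ge2$. For every sufficiently complicated
gluing of the boundaries, and in particular for some gluing,
$g(M_1\cup M_2)=g(M_1)+g(M_2)-h$.
\end{pro}

\begin{pro}
\label{pro:fill}
Let $E$ be a compact orientable 3-manifold bounded by a torus, with hyperbolic
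interior of finite volume. All but finitely many Dehn fillings of $E$ have
genus at least $g(E)-1$.
\end{pro}

We begin the construction with two disks. Divide the boundary of the first into
eight arcs $x_1,e_1,x_2,e_2,x_3,e_3,x_4,e_4$, in this cyclic order. Divide the
boundary of the second in the same way, using primes. For $j=1,2,3$ attach a
band from $e_j$ to $e_j'$, with one side joining $x_j$ to $x_j'$ and the other
joining $x_{j+1}$ to $x_{j+1}'$. Multiply the resulting planar surface by
$S^1$. The disks become solid tori $U$ and $U'$, called \emph{bindings}. The
bands become $I$-bundles over annuli, called \emph{pages}. The arcs become
annuli, whose names we keep. The annuli $x_i$ and $x_i'$ are called
\emph{sectors}. Apart from $e_4$ and $e_4'$, the boundary consists of two
annuli and two tori. One torus contains $x_2$ and $x_2'$, and the other
contains $x_3$ and $x_3'$.

To \emph{add a crosscap} to a page, replace the $I$-bundle over a small disk by
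the orientable $I$-bundle over a M\"obius band. On the boundary this adds a
\emph{tube} between the two sides of the page. To \emph{add a torus}, use the
product bundle over a once-punctured torus instead. After adding crosscaps we
can draw the following arcs on the boundary. Each has its endpoints on
$\partial e_4\cup\partial e_4'$.
\begin{itemize}
\item[$\alpha$:] crosses $x_1$, runs along page 1, and crosses $x_1'$.
\item[$\beta$:] crosses $x_1'$, passes through a tube of page 1, and goes once
around the first torus, crossing $x_2$ and $x_2'$ once each. It then returns
alongside itself, through the same tube and across $x_1'$.
\item[$\delta$:] crosses $x_4'$, passes through a tube of page 3, and goes once
around the second torus, crossing $x_3$ and $x_3'$ once each. It then returns
alongside itself.
\item[$\zeta$:] crosses $x_1',x_2',x_3',x_4'$ in turn, passing through one tube
of each page.
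\end{itemize}
We use four families of arcs. The first two are
$$a=\{\alpha,\zeta,\zeta\},\qquad b=\{\beta,\delta,\delta,\zeta,\zeta\},$$
where a repeated letter stands for two parallel copies. The families $a'$ and
$b'$ are obtained by exchanging primed and unprimed sectors. Give each single
arc, and each parallel pair, its own narrow range of the $S^1$ coordinate and
its own tubes. Then the sixteen arcs are disjoint. Finally add tori, away from
the arcs, until every component of the boundary cut along the arcs and
$\partial e_4\cup\partial e_4'$, other than $e_4$ and $e_4'$, has positive
genus. We call the result a \emph{block}. Let $N_j$ be the base surface of page
$j$, and put $w_j=-\chi(N_j)>0$ and $w=w_1+w_2+w_3$.

Fix $n\ge4$ and take $n$ blocks. Let $N_0$ be a connected non-orientable
surface with $2n$ boundary components. Let $T$ be the orientable $I$-bundle
over $N_0$, let $Q$ be its horizontal boundary, and let $\iota$ be the covering
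involution of $Q\to N_0$. Glue the vertical boundary of $T$ to the annuli $e_4$
and $e_4'$ of the blocks. This gives an orientable book of $I$-bundles $B$, with
$T$ as one more page. Write $\partial B=Q\cup\s$, where $\s$ is the part lying
in the blocks, and put $g_0=g(\partial B)$. Then
\begin{equation}
\label{eq:g0}
2g_0-2=-\chi(Q)+2nw.
\end{equation}

Join the arcs of each family cyclically by arcs in $Q$. We choose these $16n$
arcs to be disjoint, and to cut $Q$ into a connected surface $Q^\circ$ with
\begin{equation}
\label{eq:heavy}
g(Q^\circ)=n(w+1)+2.
\end{equation}
To arrange this, attach one band for each arc to a collar of $\partial Q$, and
then attach a connected surface of the required genus along the new boundary.
This determines the genus of $Q$, and it shows that $g_0/n$ is bounded
independently of $n$. The families have now become $4n$ disjoint curves, still
denoted $a,b,a',b'$ in each block. We call them the \emph{attaching curves}.
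Their complement in $\partial B$ is connected.

Let $V$ be the compression body obtained from $\partial B\times I$ by attaching
2-handles along the attaching curves, and define
$$C=B\cup V,\qquad G=\partial C=\partial_-V.$$
We are still free to change the gluing of $T$ to $V$ by a homeomorphism of $Q$
fixing $\partial Q$. We will make this choice in \eqref{eq:distance} below.

\begin{lem}
\label{lem:cover}
$C$ has a double cover $\wt C$ with a Heegaard surface of genus $g_0$ that
separates the two lifts of $G$.
\end{lem}

\begin{proof}
Extend the zero sections of the pages radially to the cores of the bindings.
Four sheets meet along each core, so we get a cycle mod 2. Let $\wt C$ be the
dual double cover. The compression body $V$ has two lifts, $V_1$ and $V_2$.
Each page lifts to a product joining $V_1$ to $V_2$. Each binding has two
lifts, and around each of them the sectors belong alternately to $V_1$ and
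$V_2$.

Split each lifted page in the middle. In every block give both lifts of $U$ to
$V_1$ and both lifts of $U'$ to $V_2$. The first side of the resulting surface
is a copy of $V$ in which, for each block, $x_1$ is glued to $x_3$ and $x_2$ is
glued to $x_4$.

Suppose that a disk in a compression body meets an annulus $A\subset\partial_+$
in one spanning arc and misses a second annulus $A'$. Gluing $A$ to $A'$ then
has the same effect as cutting along the disk and adding a 1-handle. So the
result is a compression body of the same genus. The curve $b$ crosses $x_2$
once and misses $x_4$, so we may glue $x_2$ to $x_4$. The disk bounded by $a$
survives this, since $a$ misses $x_2$ and $x_4$. It crosses $x_1$ once and
misses $x_3$, so we may now glue $x_1$ to $x_3$. Different blocks do not
interfere. Hence the first side is a compression body of genus $g_0$. The same
argument, using $b'$ and $a'$, applies to the second side.
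\end{proof}

We write $d$ for distance in the arc and curve complex of $Q$. A curve on a
surface containing $Q$ \emph{cuts} $Q$ if it cannot be isotoped off $Q$ and is
not trivial or peripheral in $Q$. It is then represented in the complex by its
intersection with $Q$ in minimal position. The word \emph{bounded} will always
refer to a universal constant. Two curves that cut $Q$ and have bounded
intersection number are at bounded distance \cite{mm2}. Let $\sigma$ be one of
the arcs in which the attaching curves meet $Q$.

The attaching curves bound disks in $V$, and these cut $V$ into $G\times I$.
Each disk leaves two \emph{scars} on the top of this product.

\begin{lem}
\label{lem:diskV}
The boundary $c$ of an essential disk in $V$ cuts $Q$, and $d(c,\sigma)$ is
bounded. In particular, $\s$ is incompressible in $V$.
\end{lem}

\begin{proof}
Put $c$ in minimal position with $\partial Q$ and with the attaching curves.
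If $c$ misses the attaching curves, put $\omega=c$. It bounds a disk $\Delta$
in the top of $G\times I$. Otherwise an outermost subdisk gives a subarc
$\omega\subset c$ with both ends on one scar, which together with an arc on the
boundary of that scar bounds a disk $\Delta$ in the top of $G\times I$. In the
second case $\Delta$ is not a bigon, so in both cases it contains a scar in its
interior.

Remove the scars from $\Delta$ and cut along $\partial Q$. Every resulting face
touches $\omega$. Otherwise it would be a planar component of $\partial B$ cut
along $\partial Q$ and the attaching curves, and there are none. Around the
interior scar choose four consecutive corners of faces. They lie alternately in
$Q$ and in $\s$. Join each corner to $\omega$ by a path in its face. Paths from
opposite corners cannot meet, as they would separate another of the corners
from $\omega$. So $\omega$ contains four points that lie alternately in $Q$ and
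in $\s$. It therefore contains a whole component of $c\cap Q$, and this
essential arc misses $\sigma$.
\end{proof}

\begin{lem}
\label{lem:surfV}
Let $J\subset V$ be a connected orientable incompressible surface, not a
sphere, with $\partial J\subset\s$. Then $J$ is parallel into $\s$, or
$g(J)\ge g(Q^\circ)$.
\end{lem}

\begin{proof}
Suppose $J$ is not parallel into $\s$. By Lemma~\ref{lem:diskV} it is not a
disk. If we $\partial$-compress $J$ along an arc of $\s$, then some component of
the result is again not parallel into $\s$, and its genus is no larger. So we
may assume that $J$ has no such $\partial$-compression.

Minimize the intersection of $J$ with the disks bounded by the attaching
curves. In such a disk $D$ the intersection consists of arcs, and no arc has
both ends on one component of $\partial D\cap\s$. The disks cut $J$ into
incompressible pieces in $G\times I$. By \cite[Proposition~3.1]{wald} each piece
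is parallel to a subsurface $Z$ of the top. Since $\partial Z$ misses
$Q^\circ$, each $Z$ either contains $Q^\circ$ or is disjoint from it. If some
$Z$ contains $Q^\circ$ we are done, so assume that none does.

If $J$ misses the disks, then its subsurface $Z$ contains no scar, and $J$ is
parallel into $\s$. Hence $J$ meets some disk $D$. Choose an arc $\mu\subset D$
with ends in $\partial D\cap Q$ that meets $J$ and crosses each arc of $J\cap D$
at most once. The ends of the two copies of $\mu$ in the scars lie outside
every $Z$. So each copy meets each $Z$ in intervals, and each interval is
parallel to an arc in $J$. These arcs close up to loops in $J$. Such a loop is
homotopic into $\mu$, so it is trivial in $V$. It is essential in $J$, since it
crosses some arc of $J\cap D$ exactly once. This contradicts the
incompressibility of $J$.
\end{proof}

The next lemma is a form of known results on disks in $I$-bundles
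\cite{li-disk,ms}.

\begin{lem}
\label{lem:diskT}
The boundary $c$ of an essential disk in $T$ cuts $Q$, and $d(c,\iota c)$ is
bounded.
\end{lem}

\begin{proof}
In minimal position, $c$ crosses the vertical boundary in $2m>0$ spanning arcs,
which we call sides. Lift the disk to a disk $\Delta\subset Q\times[-1,1]$. Its
$m$ top arcs are components of $c\cap Q$, and its $m$ bottom arcs are images of
such components under $\iota$. Make the height function Morse in the interior
of $\Delta$ and monotone on the sides. Each regular level then consists of $m$
arcs and some trivial circles.

The isotopy classes of the arcs change only at saddles that join two different
arcs. Since $\Delta$ is a disk, such a saddle merges two components of the
sublevel set that meet $\partial\Delta$. So there are at most $m-1$ of these
saddles. Each involves four sides, and $4(m-1)<2\cdot 2m$. Hence some side is
involved at most once. The top and bottom arcs that end on this side differ by
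at most one band move, so they can be made disjoint in $Q$.
\end{proof}

We now choose the gluing. Let $\varphi$ be a pseudo-Anosov map of $Q$, fixing
$\partial Q$, whose attracting lamination is not preserved by $\iota$. Such maps
exist because attracting laminations are dense among projective laminations, on
which $\iota$ acts nontrivially. The sequences $\varphi^m\sigma$ and
$\iota\varphi^m\sigma$ converge to different points of the Gromov boundary of
the complex \cite{mm1,klar}, so the distance between them tends to infinity.
After changing the gluing by a power of $\varphi$ we may therefore assume that
\begin{equation}
\label{eq:distance}
d(\sigma,\iota\sigma)>L\,(g_0+n).
\end{equation}
Here $L$ is a universal constant, large enough for Lemma~\ref{lem:level} below.
The preceding lemmas hold for every gluing.

Detach $T$ from one binding, by removing from the binding $U$ of the first block
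a collar of $e_4$. Call what is left of the book $B'$, and put $S=\partial B'$.
Then $Q\subset S$. The other side $V'$ of $S$ is a copy of $V$ in which the
sectors $x_1$ and $x_4$ of the first block are glued together.

\begin{lem}
\label{lem:diskS}
$S$ compresses to both sides. The boundary $c$ of a compressing disk cuts $Q$.
If the disk lies in $V'$ then $d(c,\sigma)$ is bounded, and if it lies in $B'$
then $d(c,\iota c)$ is bounded.
\end{lem}

\begin{proof}
The attaching curves of the second block bound disks in $V'$. An essential arc
of $N_0$ with both ends on the detached boundary component gives a vertical
disk in $B'$.

Now let $D$ be a compressing disk with boundary $c$. Consider the gluing annuli
on its side: the annulus along which $V$ is glued to itself, or the annuli
along which the pages meet the bindings. Put $c$ in minimal position with their
boundaries and with $\partial Q$, and remove closed curves of intersection from
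$D$. Let $\Delta$ be an outermost subdisk of $D$, or $D$ itself if it misses the
annuli. By minimality $\Delta$ is essential in the piece that contains it, and
it meets the gluing annuli in at most one arc. An essential disk in a binding,
or in a page other than $T$, meets them in at least two arcs. So the piece is
$V$ or $T$, and Lemma~\ref{lem:diskV} or Lemma~\ref{lem:diskT} applies to
$\partial\Delta$.

The curve $\partial\Delta$ is $c$, or a subarc of $c$ closed up outside $Q$. When
we put it in minimal position with $\partial Q$, each of its components in $Q$ is
a component of $c\cap Q$, or is made from one or two such components joined along
$\partial Q$. So $c$ cuts $Q$, and $d(c,\partial\Delta)$ is bounded.
\end{proof}

The same outermost disk argument shows that $\partial B$ is incompressible in
$B$.

Compress $S$ along one disk on each side. The region between the two resulting
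surfaces, with the two arcs dual to the disks removed, is a product
$S\times(0,1)$. We denote its levels by $S_u$, with $u$ increasing towards $B'$.
A \emph{marker} is a subsurface of some $S_u$ that is isotopic in $S_u$ to $Q$.
Call a surface $F$ \emph{generic} if it meets the dual arcs in finitely many
points and, over each compact range of $u$, the function $u|_F$ has finitely
many critical points, of Morse or birth-death type, with at most two on each
level. By a small perturbation we can make all members of a one-parameter family
generic; compare \cite{rubsch}. The next argument follows Hartshorn \cite{hart},
Scharlemann \cite{sch}, and Johnson, Minsky and Moriah \cite{jmm}.

\begin{lem}
\label{lem:level}
Let $F\subset C$ be a generic closed orientable surface of genus at most
$g_0+n$, or a generic properly embedded disk. Then $F$ misses some marker.
\end{lem}

\begin{proof}
Suppose not. Then for every regular value $u$, some curve $c_u$ of $F\cap S_u$
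cuts $Q$. Call $u$ \emph{low} if $F\cap S_u$ is disjoint from the boundary of a
compressing disk for $S_u$ on the side of $V'$. Define \emph{high} in the same
way using $B'$. Each dual arc has a point outside $F$, so values near $0$ are low
and values near $1$ are high. By Lemma~\ref{lem:diskS}, $d(c_u,\sigma)$ is
bounded when $u$ is low, and $d(c_u,\iota c_u)$ is bounded when $u$ is high.

The regular values form intervals, and we take one curve $c_u$ for each.
Consecutive curves have bounded intersection number. Choose a low interval and
a high interval, the second not below the first, such that no interval strictly
between them is low or high. If there are intervals between them, take $u_-$ in
the first of these and $u_+$ in the last. For a regular value $u\in[u_-,u_+]$,
every curve of $F\cap S_u$ that is trivial in $F$ is trivial in $S_u$. Otherwise
an innermost counterexample and Dehn's Lemma would make $u$ low or high.

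So the curves $c_u$ in this range are essential and disjoint in $F$. They fall
into at most $3(g_0+n)$ isotopy classes in $F$. Suppose that two of them cobound
an annulus in $F$. The trivial curves in which the annulus meets $S_{u_-}$ and
$S_{u_+}$ are trivial in those levels. Hence either the two curves are homotopic
in $S\times[u_-,u_+]$, or each is homotopic there to a curve of
$F\cap S_{u_\pm}$. It follows that, apart from the curves of $F\cap S_{u_\pm}$,
at most $3(g_0+n)$ isotopy classes in $S$ occur among the $c_u$.

Delete repetitions from the sequence of curves. We obtain a path from $\sigma$
to a curve $c$ with $d(c,\iota c)$ bounded, whose length is at most a bounded
multiple of $g_0+n$. This contradicts \eqref{eq:distance} when $L$ is large.
\end{proof}

An ambient isotopy that preserves the levels, followed by a reparametrization of
$u$, carries any marker to $Q\subset\partial V$. In the same way it carries two
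markers on different levels to $Q$ and a parallel horizontal copy
$Q'\subset T$. Cut $C$ along $Q$, or along $Q\cup Q'$. The result is a union of
irreducible pieces glued along the incompressible surface $\s$ and along
incompressible annuli, so it is irreducible.

We will use a standard fact about the book. An incompressible surface in the
interior of $B$ can be isotoped to meet the bindings in annuli parallel to
longitudes, and to meet the pages in copies of their horizontal boundaries. This
remains true in the complement of $Q'$.

\begin{lem}
\label{lem:simple}
$C$ is irreducible and atoroidal, and $G$ is incompressible in $C$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:level}, any sphere, properly embedded disk or torus can be
isotoped off $Q$. A sphere then bounds a ball. A disk can be moved into $V$,
where $G$ is incompressible. An incompressible torus can be moved into $B$ by
Lemma~\ref{lem:surfV}. The pages have negative Euler characteristic, so the
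torus then lies in a binding. This is impossible.
\end{proof}

Let $\F$ be the field with four elements. We write $b_2$ for the dimension of
second homology over $\F$, possibly twisted by a local system of rank one.

\begin{lem}
\label{lem:form}
Suppose $g(C)\le g_0+n$. Then there is a closed surface $F\subset B$ that divides
$C$ into two parts, $R_-\supset V$ and $R_+$, and has the following properties.
\begin{enumerate}
\item $F$ meets the bindings in annuli parallel to longitudes. It meets $T$ in
one copy of $Q$, and it meets each other page in some number, possibly zero, of
copies of the horizontal boundary.
\item For every local system $\rho$ of rank one over $\F$ on $R_-$,
$$g(C)-1\ \ge\ -\tfrac12\chi(F)+b_2(R_-,G;\rho)+b_2(R_+;\F).$$
\end{enumerate}
\end{lem}

\begin{proof}
Take a sweepout $F_t$, $0<t<1$, by minimal genus Heegaard surfaces, starting
from the side of $G$. We may assume the surfaces are generic. Consider the set
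of $t$ for which some marker lies above $F_t$, and the set of $t$ for which some
marker lies below $F_t$. Both are open. The first contains all small $t$ and the
second contains all $t$ near $1$, because a graph misses some marker. By
Lemma~\ref{lem:level} the two sets cover $(0,1)$, so they intersect. We obtain a
Heegaard surface $F_0$ with a marker on each side, and we may take these markers
to be $Q$ and $Q'$.

Compress $F_0$ in the complement of $Q\cup Q'$ until it is incompressible there.
Remove spheres, innermost first, by transferring the ball that each bounds to
the other side. The result $F$ still separates $Q$ from $Q'$, and by
\eqref{eq:g0}
$$-\chi(F)\le-\chi(F_0)\le-\chi(Q)+2n(w+1).$$
Minimize the intersection of $F$ with $\s$ and with the gluing annuli of the
book. All the pieces of $F$ then have $\chi\le0$, and at least one is a copy of
$Q$ lying between $Q$ and $Q'$. The other pieces have total $-\chi$ at most
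$2n(w+1)$. By \eqref{eq:heavy}, none of them has genus $g(Q^\circ)$ or more. So
there is no second copy of $Q$, and by Lemma~\ref{lem:surfV} and minimality $F$
misses $V$. This proves (1).

For (2), follow the right hand side through the process. The local system can
be carried backwards through each step, by restricting it or by extending it
over a 1-handle or a ball. For $F_0$ both homology groups vanish, so the right
hand side equals $g(C)-1$. A compression lowers $-\chi/2$ by one. It adds a
2-handle to one side, which raises $b_2$ by at most one, and it removes a
1-handle from the other, which does not change $b_2$. Removing a sphere raises
$-\chi/2$ by one. It deletes a ball from one side and adds a 3-handle to the
other. The 3-handle lowers $b_2$ by one, since neither side is all of $C$ and so
the corresponding $H_3$ vanishes. Thus the right hand side never increases.
\end{proof}

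\begin{lem}
\label{lem:genus}
$g(C)\ge g_0+n$.
\end{lem}

\begin{proof}
Suppose not, and take $F$ from Lemma~\ref{lem:form}. We regard the collar of $Q$
below $F$ as part of $V$. In a given block, let $m_j$ be the number of copies of
the horizontal boundary in page $j$. By \eqref{eq:g0},
\begin{equation}
\label{eq:chi}
-\tfrac12\chi(F)=g_0-1+\sum_{\text{blocks}}\ \sum_{j=1}^3(m_j-1)w_j .
\end{equation}

We first describe the local systems to be used. Assign a nonzero weight in $\F$
to each arc in which the attaching curves meet $\s$. Since $Q^\circ$ is
connected, there is a local system on $\partial B$, trivialized over $\s$, whose
holonomy along each connecting arc in $Q$ is the ratio of the weights at its two
ends. It has trivial holonomy around the attaching curves, so it extends to a
local system $\rho$ on $V$. With the ratios taken in the appropriate order,
$H_1(V,G;\rho)\cong\F^{4n}$, and the coordinates of a cycle in $\s$ are its
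weighted intersection numbers with the attaching curves.

Give $\alpha$, $\beta$ and their primed versions weight $1$. Every element of
$\F$ is a sum of two nonzero elements, so the total weight of each parallel pair
can be prescribed freely. In each block we give both pairs of type $\delta$ the
same total weight $t$, to be chosen later. Except in Case~3 below, we give the
pairs of type $\zeta$ total weight $0$, and we extend $\rho$ trivially over the
part of the block that lies in $R_-$.

Consider the exact sequence
$$H_2(R_-,G;\rho)\to H_2(R_-,V;\rho)\to H_1(V,G;\rho).$$
The middle group is a direct sum over the blocks. Call one of its elements
\emph{good} if its boundary has weighted intersection number zero with every
attaching curve. Then $b_2(R_-,G;\rho)$ is at least the number of independent
good classes. Each block meets only its own four attaching curves, so we may
treat the blocks separately.

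\medskip

\noindent{Claim 1.} Each page with $m_j=0$ provides $w_j$ independent good
classes.

\begin{proof}
Such a page lies in $R_-$. In $N_j$ take the core curve of each crosscap and two
dual curves in each added torus. These are $w_j$ curves. Consider the vertical
M\"obius bands and annuli over them. The boundaries of the annuli miss the
attaching curves. The boundary of a M\"obius band is the core of a tube. It is
crossed only by arcs that pass through the tube twice, or by a pair of type
$\zeta$. So all these classes are good. They are independent because their
intersection matrix with the $w_j$ curves is nonsingular mod 2.
\end{proof}

\noindent{Claim 2.} Each block with $m_1,m_2,m_3\le1$ provides one further
independent good class, or a class in $H_2(R_+;\F)$. The classes of the second
kind from different blocks are independent.

\begin{proof}
The surface $F$ cuts $U$ and $U'$ into solid tori, which lie alternately in
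$R_-$ and $R_+$. If the sectors $x_i$ and $x_l$, $i<l$, lie on the same piece of
$R_-\cap U$, then their cores cobound an annulus in that piece. Call this annulus
a \emph{chord}. It separates $e_i,\dots,e_{l-1}$ from $e_4$, and we assign to it
the vector
$$v_i+\dots+v_{l-1}\in(\mathbb Z/2)^3,$$
where $v_1,v_2,v_3$ is the standard basis. Do the same in $U'$. Let $\Pi$ be the
span of the vectors of all chords in $U$ and $U'$. Note that $v_j\in\Pi$ whenever
$m_j=0$.

\smallskip

\emph{Case 1: $\Pi$ and $(1,1,1)$ do not span $(\mathbb Z/2)^3$.} Choose a
nonzero vector $(c_1,c_2,c_3)$ orthogonal to both. If $c_j=1$ then $m_j=1$, so
the zero section $N_j$ lies in $R_+$. Call these pages selected. Their number is
even, and each chord cuts off an even number of them. It follows that each piece
of $R_+\cap U$ or $R_+\cap U'$ meets an even number of selected pages. So their
zero sections can be joined by annuli in these pieces to form a closed mod 2
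cycle in $R_+$. Now $R_+$ deformation retracts to a 2-complex that contains the
zero sections of its pages. Hence the cycles obtained in this way from different
blocks are independent in $H_2(R_+;\F)$.

\smallskip

\emph{Case 2: we are not in Case 1, and $\Pi$ contains $v_2$ or $v_3$.} For each
$i$, the cores of $x_i$ and $x_i'$ have the same weighted intersection numbers.
With $a$ and $a'$ these are $1,0,0,0$ for $i=1,2,3,4$. With $b$ and $b'$ they are
$0,1,t,0$. So a sum of chords with total vector $p_1v_1+p_2v_2+p_3v_3$ has
boundary whose weighted intersection numbers are
$$p_1\ \text{ with $a$ and $a'$},\qquad
p_1+(1+t)p_2+tp_3\ \text{ with $b$ and $b'$}.$$
If $v_2\in\Pi$ put $j=2$ and $t=1$. Otherwise put $j=3$ and $t=0$. A sum of
chords with total vector $v_j$ is then a good class. Consider a loop in $B$ that
runs from $U$ to $U'$ along page $j$, avoids the crosscaps and added tori, and
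returns through $T$. It has odd intersection with this class, and it misses the
classes of Claim~1. So the new class is independent of those.

\smallskip

\emph{Case 3: neither of the above.} There are four planes that do not contain
$(1,1,1)$, and the three coordinate planes each contain $v_2$ or $v_3$. So $\Pi$
is the plane of vectors with even sum. In particular $m_1=m_2=m_3=1$, and every
chord joins sector 1 to sector 3 or sector 2 to sector 4. Both kinds occur. They
cannot occur in the same binding: they would cross, so all four sectors would lie
on one piece, and then $v_1\in\Pi$. Thus this block contributes to $R_-$, up to
collars, exactly two thickened chords, one in $U$ and one in $U'$.

Extend $\rho$ across each of the two chords with a holonomy $\lambda\ne0,1$. The
boundary of a chord is then the core of one sector plus $\lambda$ times the core
of the other. An arc of type $\zeta$ crosses all four sectors of one binding once
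and misses those of the other. So it contributes $1+\lambda\neq0$ times its
weight to the intersection number with the boundary of the sum of the two chords.
Each of $a,b,a',b'$ has its own pair of type $\zeta$. Choose the total weights of
these four pairs so that the four intersection numbers vanish. The sum of the two
chords is then a nonzero good class. Claim~1 is not needed in this block, since
no $m_j$ is zero.
\end{proof}

We now add up. By Claim~1, each negative term of \eqref{eq:chi} is cancelled by
good classes. A block with some $m_j\ge2$ contributes a positive term to
\eqref{eq:chi}. Every other block contributes a further class, by Claim~2. So
Lemma~\ref{lem:form}(2) gives $g(C)-1\ge g_0-1+n$, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:simple} and Proposition~\ref{pro:li} we can glue a handlebody
$H$ to $C$ so that
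$$g(C\cup H)=g(C)\ge g_0+n.$$
The manifold $C$ is not an $I$-bundle, since $g(C)>g(G)+1$. By the theory of the
characteristic submanifold \cite{joh}, the boundaries of essential annuli in $C$
form a set of finite diameter in the curve complex of $G$. There are curves on
$G$ arbitrarily far from the set of meridians of $H$ \cite{hempel}. So we can
choose a curve $\gamma\subset G$ that is at distance at least 3 from every
meridian of $H$ and is not a boundary component of an essential annulus in $C$.
Let $E$ be the exterior of $\gamma$ in $C\cup H$. Dehn filling does not raise the
genus, so $g(E)\ge g_0+n$.

We check that $E$ is hyperbolic. The surface $G\setminus\gamma$ is incompressible
in both $C$ and $H$, so $E$ is irreducible. Take an incompressible torus in $E$
that meets $G\setminus\gamma$ minimally. Since $C$ and $H$ are atoroidal, $G$ cuts
it into incompressible annuli. An essential annulus in $H$ is disjoint from a
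meridian disk, and this would put $\gamma$ within distance 2 of a meridian. So
each annulus in $H$ is parallel to an annulus in $G$, which contains $\gamma$ by
minimality. The annuli in $C$ then have boundary parallel to $\gamma$, so they
too are parallel to annuli in $G$ that contain $\gamma$. Hence the torus is
peripheral. An atoroidal Seifert fibered space bounded by one torus has genus at
most 2. So $E$ is hyperbolic by Thurston's theorem \cite{thurston}.

The surface $G$ has two lifts to $\wt C$. So the cover extends over any
handlebody glued to $G$, and it also extends over $E$, which we may view as the
union of $C$ with the exterior in $H$ of a pushed-in copy of $\gamma$. That
exterior has a Heegaard splitting of genus $g(G)+1$. Amalgamating two copies of
this splitting with the one from Lemma~\ref{lem:cover} gives
$$g(\wt E)\le g_0+2,\qquad g(E)\ge g_0+n.$$

Next let $M$ be the filling of $E$ along the slope $1/m$, taken with respect to
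the framing of $\gamma$ given by $G$. For large $m$, the manifold $M$ is
hyperbolic \cite{thurston}, and $g(M)\ge g(E)-1$ by Proposition~\ref{pro:fill}.
This filling changes the gluing of $H$ by a power of the Dehn twist about
$\gamma$. So $M$ is again the union of $C$ and a handlebody, and $\wt M$ is the
union of $\wt C$ and two handlebodies. The surface from Lemma~\ref{lem:cover} is
a Heegaard surface for $\wt M$. Therefore
$$g(\wt M)\le g_0,\qquad g(M)\ge g_0+n-1.$$

In both cases the genus drops by at least $n-2$, and $n\ge4$ was arbitrary. Since
$g_0/n$ is bounded independently of $n$, the drop is at least a fixed positive
multiple of the genus of the cover. Replacing $n$ by $n+2$ gives the theorem.
\end{proof}

\end{document}
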